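\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\wt{\widetilde}
\def\ol{\overline}
\def\lk{\operatorname{lk}}
\def\Stab{\operatorname{Stab}}
\numberwithin{equation}{section}

\begin{document}

\title[Graphs of Special Cube Complexes]{A Criterion for Graphs of Special Cube Complexes to be Virtually Special}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite graph of compact virtually special cube complexes with malnormal edge groups is virtually special. This removes the hyperbolicity hypothesis from the combination theorem of Haglund and Wise.
\end{abstract}

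\maketitle

\section{Statement of the Main Results}\label{sec:intro}

\noindent
A \emph{graph of cube complexes} consists of a finite connected graph, compact connected non-positively curved cube complexes $X_v$ and $Y_e$ for its vertices $v$ and edges $e$, and a local isometry $\varphi_\e\colon Y_e\to X_v$ for each end $\e$ of $e$, where $v$ is the vertex at that end. Loops are allowed. Attaching the cylinders $Y_e\times[0,1]$ to the $X_v$ gives a non-positively curved cube complex, the \emph{total space}.

Let $\varphi_i\colon Y_i\to X$ be a finite family of local isometries of compact connected cube complexes, and let $P_i\leq \pi_1X$ be the image of $\pi_1Y_i$. The family is \emph{malnormal} if $gP_ig^{-1}\cap P_j\neq\{1\}$ forces $i=j$ and $g\in P_i$. We call a graph of cube complexes \emph{malnormal} if, for each $v$, the maps $\varphi_\e$ with target $X_v$ form a malnormal family.

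A non-positively curved cube complex is \emph{special} if its hyperplanes are two-sided, none of them self-intersects or self-osculates, and no two of them inter-osculate. It is \emph{virtually special} if it has a special finite cover. The fundamental group of a compact virtually special complex is linear over $\Z$, and in particular residually finite \cite{HW08}. The basic tool for producing such complexes is the following theorem from \cite{HW12}. It underlies Wise's work on hierarchies and, through it, Agol's theorem \cite{Ag13}.

\begin{theorem}[Haglund--Wise]\label{thm:HW}
Let $X$ be the total space of a malnormal graph of cube complexes whose vertex spaces are virtually special. If $\pi_1X$ is word-hyperbolic, then $X$ is virtually special.
\end{theorem}

The extensions of this theorem that we know of all retain some form of hyperbolicity. Huang and Wise \cite{HuW24} weaken malnormality to finite stature, but assume that the vertex groups are hyperbolic. Oreg\'on-Reyes \cite{OR23} and Groves and Manning \cite{GM} work with relatively hyperbolic groups. Shepherd \cite{Sh23} carried several ingredients of \cite{HW12} over to arbitrary special cube complexes, and left open whether there is a non-hyperbolic combination theorem. Our main theorem settles this problem.

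\begin{theorem}\label{thm:main}
Let $X$ be the total space of a malnormal graph of cube complexes whose vertex spaces are virtually special. Then $X$ is virtually special.
\end{theorem}

Suppose a compact complex is cut along disjoint, embedded, two-sided hyperplanes. If their fundamental groups form a malnormal family, then the stabilizers of distinct edges of the Bass--Serre tree intersect trivially, so the resulting graph of cube complexes is malnormal. This gives the following reformulation.

\begin{corollary}\label{cor:main}
Let $X$ be a compact connected non-positively curved cube complex, and let $E_1,\dots,E_k$ be disjoint, embedded, two-sided hyperplanes whose fundamental groups form a malnormal family in $\pi_1X$. If each component of the complement of their open carriers is virtually special, then so is $X$. In particular $\pi_1X$ is then linear over $\Z$ and residually finite.
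\end{corollary}

We need some terminology for the main new ingredient. An \emph{elevation} of a local isometry $Y\to X$ to a cover $X'\to X$ is a component of $Y\times_XX'$, together with its map to $X'$. Let $Y'$ be a subcomplex of $X'$. A set $J$ of hyperplanes of $X'$ is \emph{trivial on $Y'$} if every closed path in $Y'$ whose edges are all dual to members of $J$ is null-homotopic. A local isometry $Z\to X'$ has \emph{trivial wall projection onto $Y'$} if the set of hyperplanes crossing $Z$ is trivial on $Y'$. Retracts are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:isolate}
Let $X$ be a compact virtually special cube complex, and let $Y\to X$ be a member of a malnormal family. Then $P=\pi_1Y$ has a finite-index subgroup $\dot P$ with the following property. For each finite-index subgroup $P'\leq\dot P$ there is a finite special cover $X'\to X$ such that
\begin{enumerate}
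\item the based elevation of $Y$ is $Y'=\wt Y/P'$, and it is embedded in $X'$ as a retract;
\item every other elevation of a member of the family, including every other elevation of $Y$ itself, has trivial wall projection onto $Y'$.
\end{enumerate}
\end{theorem}

For hyperbolic $\pi_1X$ this goes back to \cite[Corollary~5.8]{HW12}. Without hyperbolicity, Shepherd \cite[Theorem~1.7]{Sh23} treated elevations of two different members of the family. He singled out the case of two elevations of the same member as the main obstacle to a combination theorem.

The plan of our proof has a parallel in Aschenbrenner and Friedl's study of HNN extensions of finite $p$-groups \cite{AF11}. They first pass to a finite cover in which the two associated subgroups meet only in their \emph{core}, the part of the intersection that no such cover can remove \cite[Lemma~5.7]{AF11}. They then extend the remaining partial isomorphism to an automorphism of a larger finite group \cite[Proposition~5.2]{AF11}. We use none of their statements, but we take two analogous steps. In Lemma~\ref{lem:unwind} we construct covers in which the overlap of $Y$ with any of its other elevations is confined to its overlap with a single adjacent hyperplane, and malnormality lets us make the latter trivial. In Lemma~\ref{lem:extension} we extend partial isomorphisms between finite graphs of hyperplane colours.

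Several ideas are borrowed. Comparing the two sides of an edge space through its canonical completion is the symmetric covering argument of \cite{HW12}, which we refine in Proposition~\ref{prop:match}. Lemma~\ref{lem:extension} is a form of Hrushovski's theorem \cite{Hr92}, proved by separability as in \cite{HL00}. Finite quotients that are stable under deleting generators, which appear in Lemma~\ref{lem:unwind}, are also central to \cite{ABO}. We do not prove Shepherd's conjecture on commanding malnormal subgroups \cite[Conjecture~1.5]{Sh23}, and we do not treat edge groups that fail to be malnormal.

\subsection*{Conventions}
All cube complexes are non-positively curved. Paths are edge paths, and distances are measured in the $1$-skeleton. A hyperplane \emph{crosses} $Z\to X$ if it is dual to the image of an edge of $Z$. We write $N(W)$ for the carrier of a hyperplane $W$, and $\lk W$ for the set of hyperplanes crossing $W$. Our special complexes are the directly special complexes of \cite{Sh23}. Thus no edge is a loop, distinct edges at a vertex are dual to distinct hyperplanes, and they span a square exactly when these hyperplanes cross. A complex with a local isometry to a special complex is special.

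\section{Preliminaries on Special Cube Complexes}\label{sec:prelim}

\noindent
Let $X$ be compact, connected and special, and orient its hyperplanes. Let $A(X)$ be the right-angled Artin group with one generator for each hyperplane, where two generators commute if the hyperplanes cross. Each path in $X$ has a \emph{label} in $A(X)$. By \cite{HW08}, labels define a local isometry from $X$ to the Salvetti complex. So $\pi_1X$ embeds in $A(X)$, and geodesics in $\wt X$ are labelled by reduced words. For a set $J$ of hyperplanes let $A_J$ be the subgroup generated by $J$. A path with label in $A_J$ is homotopic, relative to its endpoints, to a path whose edges are dual to members of $J$.

Suppose a group acts on a CAT(0) cube complex. A subgroup is \emph{convex} if it acts cocompactly on a convex subcomplex. For example, $A_J$ and the finite-index subgroups of $\pi_1X$ are convex in $A(X)$. We quote two results.

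\begin{theorem}[{\cite[Theorem~A.1]{OR23}}]\label{thm:double}
Let $G$ act properly and cocompactly on a CAT(0) cube complex, and suppose that a finite-index subgroup acts freely with special quotient. If $K$ and $K'$ are convex subgroups and $g\in G$, then $KgK'$ is closed in the profinite topology of $G$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.7]{Sh23}}]\label{thm:shepherd}
Let $Z\to X$ and $Y\to X$ be local isometries of compact virtually special cube complexes, such that $\pi_1Z$ intersects every conjugate of $\pi_1Y$ trivially. Then there is a finite special cover of $X$ in which all elevations of $Z$ and $Y$ are embedded, and each elevation of $Z$ has trivial wall projection onto each elevation of $Y$.
\end{theorem}

If $Z$ has trivial wall projection onto $Y$, then in any further cover each elevation of $Z$ has trivial wall projection onto each elevation of $Y$. Recall also that a finite-index subgroup of a finitely generated group contains a \emph{fully invariant} one, that is, one mapped into itself by all endomorphisms. (Intersect the kernels of all morphisms to a suitable finite group.)

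Let $Y$ be a connected locally convex subcomplex of $X$. A \emph{retraction} $r\colon X\to Y$ is a map of $2$-skeleta which is the identity on $Y$, and which sends each cell onto a cell by a coordinate projection. If there is one, we call $Y$ a \emph{retract} of $X$. For instance, the nearest-point projection onto a convex subcomplex of a CAT(0) cube complex is a retraction.

\begin{lemma}\label{lem:retract}
Let $r\colon X\to Y$ be a retraction, with $X$ special, and let $W$ and $W'$ be hyperplanes of $X$ that cross $Y$.
\begin{enumerate}
\item The edges of $Y$ dual to $W$ are dual to a single hyperplane of $Y$, and $r$ sends each edge dual to $W$ to one of them.
\item If $W$ and $W'$ cross, then they cross in $Y$.
\item An edge dual to $W$ which has a vertex in $Y$ lies in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two opposite sides of a square are either both collapsed by $r$, or sent to edges that are parallel in $Y$. This gives (1). It follows that a square in which $W$ and $W'$ cross is sent to a square, which gives (2). If $f$ is an edge as in (3), then $f$ and $r(f)$ share a vertex and are both dual to $W$, so $f=r(f)$.
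\end{proof}

Finally we recall the canonical completion of \cite{HW08}, in the form given in \cite[Section~3]{Sh23}. Let $\psi\colon Y\to X$ be a local isometry of compact special complexes, and let $W$ be a hyperplane of $X$. At a vertex $y$ of $Y$ there is at most one edge whose image is dual to $W$. Let $\tau_W(y)$ be the other end of that edge, and put $\tau_W(y)=y$ if there is none. The maps $\tau_W$ are involutions of the vertex set $Y^0$, and they commute when the hyperplanes cross. The \emph{completion} $C(\psi)$ is the finite, possibly disconnected, cover of $X$ with vertex set $X^0\times Y^0$, in which an edge from $x$ to $x'$ dual to $W$ lifts to edges from $(x,y)$ to $(x',\tau_Wy)$. The \emph{diagonal} $y\mapsto(\psi(y),y)$ embeds $Y$ in $C(\psi)$, and the second coordinate defines a retraction onto it.

\section{Isolating an Elevation}\label{sec:isolate}

\noindent
This section contains the proof of Theorem~\ref{thm:isolate}. The difficulty is that its conclusion is not inherited by finite covers: the preimage of $Y'$ may have several components, and nothing is known about their wall projections onto each other. Lemma~\ref{lem:unwind} supplies arbitrarily deep covers in which this is under control.

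We say that a hyperplane \emph{touches} a subcomplex if it is dual to an edge which has a vertex in the subcomplex but is not contained in it. By Lemma~\ref{lem:retract}(3), a hyperplane touching a retract does not cross it.

\begin{lemma}\label{lem:thick}
Let $Y\to X$ be a local isometry of compact connected special complexes such that $P=\pi_1Y$ is malnormal in $G=\pi_1X$. Then $\wt Y$ lies in a convex subcomplex $\wt Y^+$ of $\wt X$, invariant and cocompact under $P$, which is crossed by every hyperplane with non-trivial stabilizer in $P$.
\end{lemma}

\begin{proof}
Let $n$ be the number of vertices of $X$. Suppose that $1\neq\gamma\in P$ stabilizes the hyperplane $U$. We show that $d(\wt Y,N(U))<n$. The $n$-fold cubical neighbourhood of $\wt Y$, which is convex and cocompact, then has the required property.

Let $\beta$ be a shortest path from $\wt Y$ to $N(U)$, with initial vertex $y$. The hyperplanes crossed by $\beta$, or by $\gamma\beta$, are those separating $\wt Y$ from $N(U)$. A hyperplane separating $y$ from $\gamma y$ crosses $\wt Y$, so it crosses neither $\beta$ nor $\gamma\beta$. It therefore separates their terminal vertices, and so crosses $N(U)$. Hence it crosses every hyperplane that $\beta$ crosses. Embed $G$ in $A(X)$ using the base point $y$. We have shown that $\gamma$ commutes with each letter of the label of $\beta$.

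If $\beta$ has length at least $n$, then it contains distinct vertices $x$ and $cx$ with $c\in G$. The element $c$ is a word in the letters of $\beta$, so it commutes with $\gamma$. By malnormality $c\in P$. But then $x$ and $cx$ have the same distance from $\wt Y$, which is impossible on a shortest path.
\end{proof}

\begin{lemma}\label{lem:touch}
Let $\varphi\colon Y\to X$ be a local isometry of compact connected special complexes. Suppose that every hyperplane of $\wt X$ with non-trivial stabilizer in $P=\pi_1Y$ crosses $\wt Y$. Then there is a finite cover $X_0$ of $X$ in which the based elevation $Y_0$ of $Y$ is embedded as a retract, and such that $\lk u$ is trivial on $Y_0$ for every hyperplane $u$ touching $Y_0$.
\end{lemma}

\begin{proof}
Let $D$ be the number of $P$-orbits of oriented edges of $\wt X$ that start in $\wt Y$. Let $U$ be a hyperplane not crossing $\wt Y$. Its stabilizer in $P$ is trivial, so the edges dual to $U$ that start in $\wt Y$ lie in different orbits. Hence the convex subcomplex $\wt Y\cap N(U)$ has at most $D$ vertices, and at most $D$ hyperplanes.

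By Theorem~\ref{thm:double}, the stabilizers in $P$ of hyperplanes of $\wt Y$ are separable. So there is a finite cover $Y_0$ of $Y$ such that no geodesic of length $D+1$ in $\wt Y$ crosses two lifts of the same hyperplane of $Y_0$. Then a closed path in $Y_0$ which crosses at most $D$ different hyperplanes of $Y_0$ is null-homotopic. Otherwise its powers would give arbitrarily long geodesics in $\wt Y$ crossing only lifts of these hyperplanes.

Let $X_0$ be the component of $C(Y_0\to X)$ which contains the diagonal, and let $r\colon X_0\to Y_0$ be the retraction. The diagonal is embedded, so it is the based elevation of $Y$. Suppose $u$ touches $Y_0$ at the vertex $y$, and let $\bar u$ be its image in $X$. Lift $y$ to $\tilde y\in\wt Y$, and lift the edge dual to $u$ at $y$ to an edge at $\tilde y$. This edge is not in $\wt Y$, so its dual hyperplane $U$ does not cross $\wt Y$.

Let $W\in\lk u$ cross $Y_0$. There is a path $\alpha$ from $y$, running along one side of $N(u)$, whose last edge is dual to $W$. All edges of $\alpha$, and hence all edges of $r(\alpha)$, map to edges of $X$ dual to members of $\lk\bar u$. Lift $r(\alpha)$ to a path in $\wt Y$ starting at $\tilde y$. Since $X$ is special, each successive edge of the lift spans a square with an edge dual to $U$. So the lift stays in $\wt Y\cap N(U)$. By Lemma~\ref{lem:retract}(1), the last edge of $r(\alpha)$ is dual to the hyperplane of $Y_0$ determined by $W$. Thus the members of $\lk u$ determine at most $D$ hyperplanes of $Y_0$, and $\lk u$ is trivial on $Y_0$.
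\end{proof}

The next lemma is the heart of the paper. It makes no assumption of malnormality.

\begin{lemma}\label{lem:unwind}
Let $Y_0$ be a retract of a compact connected special complex $X_0$, and put $P_0=\pi_1Y_0\leq\G_0=\pi_1X_0$. Let $\G$ be a finite-index subgroup of $\G_0$ containing $P_0$. Then there is a finite-index subgroup $\G_1$ with $P_0\leq\G_1\leq\G$ whose cover $X_1\to X_0$ has the following property. Let $Y_1\cong Y_0$ be the based component of the preimage of $Y_0$, and let $Z$ be any other component. Then there is a hyperplane $u$ touching $Y_0$ such that every hyperplane crossing both $Y_1$ and $Z$ maps to a member of $\lk u$.
\end{lemma}

\begin{proof}
Put $A=A(X_0)$. Let $\mathcal H$ be the set of hyperplanes of $X_0$, let $O\subseteq\mathcal H$ consist of those touching $Y_0$, and put $B=A_{\mathcal H\setminus O}$. Paths in $Y_0$ have labels in $B$. Conversely, a path that starts in $Y_0$ and crosses no member of $O$ stays in $Y_0$. Hence
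\[ \G_0\cap B=P_0. \]
It follows that $\gamma\notin B\G$ for each $\gamma\in\G_0\setminus\G$. By Theorem~\ref{thm:double} there is a fully invariant finite-index subgroup $V$ of $A$ such that $\gamma\notin B\G V$ for a representative $\gamma$ of each non-trivial coset in $\G_0/\G$. Then
\[ \G_1:=\G_0\cap BV \]
satisfies $P_0\leq\G_1\leq\G$. A vertex of $X_1$ is described by a pair $(x,BVa)$, where $a$ is the label of a path in $X_0$ from the base point to $x$. The vertices of $Y_1$ are the pairs $(y,BV)$ with $y\in Y_0$. Fix a vertex $(y,BVa)$ of $Z$. Then $a\notin BV$, and every vertex of $Z$ has the form $(y',BVab)$ with $b\in B$.

\begin{claim}
There is $u\in O$ with $a\notin A_{\mathcal H\setminus\{u\}}V$.
\end{claim}

Let $\kappa_u$ be the endomorphism of $A$ that kills $u$ and fixes the other generators. It induces an endomorphism of $A/V$. If the claim fails, then $\kappa_u$ fixes $aV$ for every $u\in O$. The composite of these $\kappa_u$ maps $A$ into $B$, so $a\in BV$, a contradiction.

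\medskip

Fix $u$ as in the claim. Suppose a hyperplane of $X_1$, with image $W$ in $X_0$, crosses both $Y_1$ and $Z$. Then a path along one side of its carrier joins a vertex of $Y_1$ to a vertex of $Z$, and its label $h$ lies in $A_{\lk W}$. So $BVh=BVab$ for some $b\in B$, and therefore $a\in BhBV$. If $u$ were not in $\lk W$, this would give $a\in A_{\mathcal H\setminus\{u\}}V$. Hence $u$ crosses $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolate}]
The elevations of a malnormal family to a finite cover form a malnormal family, so we may assume that $X$ is special. We may also replace $Y$ by the complex $\wt Y^+/P$ from Lemma~\ref{lem:thick}. Indeed, the elevations of $Y$ and of $\wt Y^+/P$ correspond bijectively, each of the former lies in the corresponding one of the latter, and the nearest-point projection $\wt Y^+\to\wt Y$ is an equivariant retraction.

Now take $X_0$ and a retraction $r\colon X_0\to Y_0$ as in Lemma~\ref{lem:touch}. Write $\G_0=\pi_1X_0$ and $P_0=\pi_1Y_0$, and view $r_*$ as an endomorphism of $\G_0$. Let $Z_1,\dots,Z_m$ be the elevations to $X_0$ of members of the family, other than $Y_0$. By malnormality, Theorem~\ref{thm:shepherd} applies to each pair $Z_j$, $Y_0$. So there is a fully invariant finite-index subgroup $N$ of $\G_0$ such that, in the corresponding cover, each elevation of each $Z_j$ has trivial wall projection onto each elevation of $Y_0$.

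Apply Lemma~\ref{lem:unwind} to $\G=P_0N$ to obtain $\G_1$, $X_1$ and $Y_1$. By the choice of $X_0$, every other component of the preimage of $Y_0$ in $X_1$ has trivial wall projection onto $Y_1$. Put $\dot P=P_0\cap N$. Given $P'\leq\dot P$ of finite index, let $X'$ be the cover corresponding to
\[ \G'=\G_1\cap r_*^{-1}(P'). \]
This is the pullback of the cover $Y'\to Y_0$ along $X_1\to X_0\xrightarrow{r}Y_0$. Hence the whole preimage of $Y_1$ in $X'$ is a single copy of $Y'$, and $r$ lifts to a retraction $X'\to Y'$. This proves (1).

We next check that $\G'\leq N$. Write $\gamma\in\G'$ as $\gamma=pn$ with $p\in P_0$ and $n\in N$. Both $r_*(\gamma)=p\,r_*(n)$ and $r_*(n)$ lie in $N$, so $p\in N$ and $\gamma\in N$.

Finally, let $Z\neq Y'$ be an elevation to $X'$ of a member of the family. If $Z$ covers some $Z_j$, then it has trivial wall projection onto $Y'$ because $\G'\leq N$. Otherwise $Z$ covers a component of the preimage of $Y_0$ in $X_1$. That component is not $Y_1$, so again the wall projection is trivial. This proves (2).
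\end{proof}

\section{Examples}\label{sec:examples}

\noindent
The first example below satisfies the hypotheses of Theorem~\ref{thm:main}, although its fundamental group is not even relatively hyperbolic. The second shows that some hypothesis on the edge groups is needed.

\subsection{An HNN extension of a right-angled Artin group}
Let
\[ A=\langle x_i,\ i\in\Z/5\Z \mid [x_i,x_{i+1}]=1\rangle,\qquad w=x_0x_2x_4x_1x_3,\qquad w'=x_0x_2x_4x_1x_3^{-1}. \]
Cyclically consecutive letters of $w$ do not commute, and likewise for $w'$. So these words define two local isometries from a circle of length $5$ to the Salvetti complex of $A$. The images of $w$ and $w'$ in the abelianization are primitive and linearly independent. By \cite{Se89}, the centralizer of a non-trivial power of $w$ is $\langle w\rangle$, and similarly for $w'$. Hence the two maps form a malnormal family, and
\[ G=\langle A,t\mid t^{-1}wt=w'\rangle \]
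is the fundamental group of a compact virtually special complex.

Suppose $G$ is hyperbolic relative to some collection of subgroups. Each subgroup $\langle x_i,x_{i+1}\rangle\cong\Z^2$ is parabolic, and consecutive ones have infinite intersection. So $A$ lies in one maximal parabolic subgroup $Q$. Since $Q\cap t^{-1}Qt$ is infinite, $t\in Q$, and so $Q=G$.

\subsection{Graphs of graphs}
Burger and Mozes \cite{BM00} constructed compact square complexes which are total spaces of graphs of finite graphs, and whose fundamental groups are infinite and simple. Here the vertex spaces are virtually special, but the total space is not. The edge groups have finite index in the vertex groups.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\noindent
In subsection~\ref{sec:ext} we prove an extension lemma for finite graphs, and in subsection~\ref{sec:colour} we express virtual specialness in terms of colourings. In subsection~\ref{sec:match} we colour the vertex spaces compatibly, and in subsection~\ref{sec:end} we assemble these colourings. All graphs of colours below are simplicial.

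\subsection{An extension lemma}\label{sec:ext}

\begin{lemma}\label{lem:extension}
Let $K$ act cocompactly and without inversions on a tree $T$, with finite vertex stabilizers. Suppose we are given, $K$-equivariantly, finite graphs $\Delta_t$ and $\Delta_f$ for the vertices $t$ and edges $f$ of $T$, and an embedding of $\Delta_f$ as an induced subgraph of $\Delta_t$ whenever $t$ is an end of $f$. Then there are a finite graph $\Delta$, a finite-index subgroup $F\leq K$, and embeddings $\iota_t\colon\Delta_t\to\Delta$ as induced subgraphs, such that the embeddings at the two ends of each edge $f$ agree on $\Delta_f$, and $\iota_{gt}\circ g=\iota_t$ for all $g\in F$.
\end{lemma}

\begin{proof}
Glue the $\Delta_t$ along the $\Delta_f$ to get a graph $\wt\Delta$. Since $T$ is a tree, each $\Delta_t$ embeds in $\wt\Delta$, and each vertex $a$ of $\wt\Delta$ occurs over a subtree $T_a$. If $a,b\in\Delta_t$ are adjacent in $\Delta_{t'}$, then both occur along the path from $t'$ to $t$, so they are adjacent in $\Delta_t$. Thus $\Delta_t$ is an induced subgraph of $\wt\Delta$.

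The group $K$ has finitely many orbits of vertices and of edges in $\wt\Delta$. It also has finitely many orbits of pairs $(t,a)$ with $a\in\Delta_t$. So $\Stab(a)$ acts cocompactly on $T_a$, and is a convex subgroup of the virtually free group $K$.

Let $a,b$ be distinct vertices of $\Delta_t$. The set of $g\in K$ with $gb=a$ is a finite union of double cosets $\Stab(a)g\Stab(b)$, and so is the set of $g$ with $gb$ adjacent to $a$. Both sets are closed, by Theorem~\ref{thm:double}. The first does not contain $1$, and the second contains $1$ only if $a$ and $b$ are adjacent. There are finitely many triples $(t,a,b)$ up to the action of $K$. So some normal finite-index subgroup $F$ misses all of these sets that do not contain $1$. Let $\Delta$ be the graph of $F$-orbits of vertices of $\wt\Delta$, two distinct orbits being adjacent if they contain adjacent vertices. The natural maps $\iota_t$ have the required properties.
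\end{proof}

\subsection{Colourings}\label{sec:colour}
A \emph{colouring} of a cube complex without loops by a graph $\Delta$ assigns a vertex of $\Delta$ to each edge, subject to the following conditions. Opposite sides of a square have the same colour. Distinct edges at a vertex have distinct colours, and they span a square if and only if their colours are adjacent. In particular each hyperplane has a well-defined colour.

\begin{lemma}\label{lem:criterion}
Let $X$ be a compact connected cube complex. If $\wt X$ has a colouring by a finite graph which is invariant under a finite-index subgroup of $\pi_1X$, then $X$ is virtually special.
\end{lemma}

\begin{proof}
The colouring descends to a finite cover, which has no loops. The conditions above rule out self-intersection, self-osculation and inter-osculation there. Pass to the further finite cover in which every closed path uses each colour an even number of times. Each vertex now has a parity for each colour. Orient each edge from even to odd parity for its own colour. Opposite sides of a square get the same orientation, so all hyperplanes are two-sided.
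\end{proof}

Let $\psi\colon Y\to X$ be a local isometry of compact special complexes. For a hyperplane $W$ of $X$, let $\Sigma_W$ be the group of permutations of $Y^0$ generated by $\tau_W$ and the $\tau_{W'}$ with $W'\in\lk W$. Let $\Lambda(\psi)$ be the finite graph whose vertices are the pairs $(W,S)$ with $S$ an orbit of $\Sigma_W$. Here $(W,S)$ and $(W',S')$ are adjacent if $W$ crosses $W'$ and $S\cap S'\neq\emptyset$. We give the colour $(W,\Sigma_Wy)$ to the edge of $C(\psi)$ at $(x,y)$ which lies over an edge dual to $W$.

\begin{lemma}\label{lem:diagonal}
This defines a colouring of $C(\psi)$. Two hyperplanes of the diagonal $Y$ are equal if they have the same colour, and cross in $Y$ if they have adjacent colours.
\end{lemma}

\begin{proof}
The colour does not depend on the chosen end of the edge, since $\tau_W\in\Sigma_W$. Opposite sides of a square have the same colour, since $\tau_{W'}\in\Sigma_W$ for $W'\in\lk W$. The condition at a vertex $(x,y)$ holds because $X$ is special and all orbits occurring there contain $y$.

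Let $U$ be a hyperplane of $Y$ lying over $W$, and let $y\in N(U)$. An edge at $y$ whose image is dual to a member of $\lk W$ spans a square with the edge dual to $U$ at $y$. Hence $\Sigma_Wy$ is the vertex set of $N(U)$. So if $U$ and $U'$ have equal or adjacent colours, then they are dual to edges at a common vertex. The images of these edges are equal, respectively span a square. As $\psi$ is a local isometry, the same holds for the edges themselves.
\end{proof}

\subsection{Matching the two sides of an edge space}\label{sec:match}
From now on we fix a malnormal graph of cube complexes with virtually special vertex spaces. We may assume that it has at least one edge. Write $G_v=\pi_1X_v$ and $P_e=\pi_1Y_e$. When an end $\e$ of $e$ at $v$ is under discussion, we use $\varphi_\e$ to regard $P_e$ as a subgroup of $G_v$, and $\wt Y_e$ as a convex subcomplex of $\wt X_v$.

\begin{proposition}\label{prop:match}
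There are finite graphs $\Delta_v$ and $\Delta_e$ with actions of $G_v$ and $P_e$, equivariant colourings $c_v$ of $\wt X_v$ and $c_e$ of $\wt Y_e$ by these graphs, and normal finite-index subgroups $N_v\leq G_v$ and $N_e\leq P_e$ acting trivially on these graphs, such that the following hold for each end $\e$ of $e$ at $v$:
\begin{enumerate}
\item $N_v\cap P_e=N_e$;
\item $\Delta_e$ embeds $P_e$-equivariantly as an induced subgraph of $\Delta_v$, in such a way that $c_v$ restricts to $c_e$;
\item an edge of $\wt X_v$ with a vertex in $\wt Y_e$ and colour in $\Delta_e$ lies in $\wt Y_e$;
\item if $n\in N_v$ and $n\wt Y_e$ meets $\wt Y_e$, then $n\in P_e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:isolate} to each $\varphi_\e$, as a member of the malnormal family at its vertex. For each edge $e$ choose a finite-index subgroup $P'_e$ of $P_e$ which lies in the subgroups $\dot P$ for both ends, and put $Y'_e=\wt Y_e/P'_e$. For each end $\e$ of $e$ at $v$ we get a finite special cover $X'_\e$ of $X_v$ containing $Y'_e$ as a retract. All other elevations of edge spaces at $v$ have trivial wall projection onto $Y'_e$.

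The completion $C'_\e=C(Y'_e\to X'_\e)$ is a finite cover of $X_v$. The group $G_v$ acts on the finite set of lifts $\wt X_v\to C'_\e$ of the covering map $\wt X_v\to X_v$. Let $M_v$ be the intersection of the kernels of these actions, over all ends at $v$. For each $e$ choose a finite-index subgroup $P''_e\leq P'_e$ which lies in $M_v$ at both ends of $e$. Put $Y''_e=\wt Y_e/P''_e$, and form
\[ C_\e=C(Y''_e\to X'_\e),\qquad C_e=C(Y''_e\to Y'_e), \]
coloured as in Lemma~\ref{lem:diagonal}. There is a covering map $C_\e\to C'_\e$ induced by $Y''_e\to Y'_e$.

The complex $C_e$ and its colouring are defined without reference to an end of $e$. A hyperplane of $X'_\e$ which does not cross $Y'_e$ acts trivially on the vertices of $Y''_e$. Together with Lemma~\ref{lem:retract}(1) and (2), this shows that $C_e$ is the preimage of $Y'_e$ in $C_\e$. It also shows that the colour graph of $C_e$ is an induced subgraph of that of $C_\e$, and that the two colourings agree on $C_e$.

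Let $\Omega_\e$ be the finite set of lifts $\wt X_v\to C_\e$ of $\wt X_v\to X_v$, and let $\Omega_v$ be the disjoint union of the $\Omega_\e$ over all ends at $v$. For an edge $f$ of $\wt X_v$ put
\[ c_v(f)=\big(\text{colour of }\omega(f)\big)_{\omega\in\Omega_v}. \]
Let $\Delta_v$ be the set of tuples which occur, two of them being adjacent if they are adjacent in every coordinate. The group $G_v$ permutes $\Omega_v$, and hence acts on $\Delta_v$. The map $c_v$ is an equivariant colouring. Let $N_v$ be the kernel of the action on $\Omega_v$. Define $c_e$, $\Delta_e$ and $N_e$ in the same way from the set $\Omega_e$ of lifts $\wt Y_e\to C_e$ of $\wt Y_e\to Y_e$. This set contains the diagonal lift $\delta\colon\wt Y_e\to Y''_e\subseteq C_e$, whose stabilizer is $P''_e$.

Now fix an end $\e$ of $e$ at $v$. Let $\omega\in\Omega_{\e'}$, where $\e'$ is an end at $v$ of an edge $e'$. The composite $\wt Y_e\to C_{\e'}\to X'_{\e'}$ factors through an elevation $Z$ of $\varphi_\e$. Call $\omega$ \emph{native} if $\e'=\e$ and $Z=Y'_e$, and \emph{foreign} otherwise. Restriction to $\wt Y_e$ is a $P_e$-equivariant bijection from the native elements of $\Omega_v$ to $\Omega_e$.

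\begin{claim}
The group $P''_e$ fixes every foreign element of $\Omega_v$.
\end{claim}

Let $\omega\in\Omega_{\e'}$ be foreign, let $\gamma\in P''_e$, and let $\alpha$ be a path in $\wt Y_e$ from a vertex $y$ to $\gamma y$. Since $\gamma\in M_v$, the image of $\omega(\alpha)$ in $C'_{\e'}$ is closed. Its second coordinate is thus a closed path in $Y'_{e'}$, and each edge of this path is dual to a hyperplane crossing $Z$. As $Z$ has trivial wall projection onto $Y'_{e'}$, the path is null-homotopic, so its lifts to $Y''_{e'}$ are closed. Hence $\omega(\alpha)$ is closed, which means that $\omega\circ\gamma=\omega$. This proves the claim.

\medskip

An element of $N_e$ fixes $\delta$, so it lies in $P''_e$ and fixes all foreign elements. This proves (1).

Let $W$ and $W'$ be hyperplanes of $\wt Y_e$. The tuple $c_e(W)$ consists of the native coordinates of $c_v(W)$. For (2) we must show that equality, or adjacency, of the native coordinates of $W$ and $W'$ implies the same for the foreign coordinates. Apply Lemma~\ref{lem:diagonal} to the coordinate $\delta$. It gives $\gamma\in P''_e$ such that $W'$ equals $\gamma W$, respectively crosses $\gamma W$. Then all coordinates of $W'$ and $\gamma W$ are equal, respectively adjacent. By the claim, $\gamma W$ and $W$ have the same foreign coordinates. This proves (2).

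Let $\pi\colon\wt X_v\to X'_\e$ be the covering map induced by the native element extending $\delta$. It is $N_v$-invariant, and $\wt Y_e$ is a component of $\pi^{-1}(Y'_e)$. If $f$ is an edge as in (3), then $\pi(f)$ has a vertex in $Y'_e$ and is dual to a hyperplane crossing $Y'_e$. So $\pi(f)\subseteq Y'_e$ by Lemma~\ref{lem:retract}(3), and (3) follows. Finally, suppose that $n\in N_v$ and that $y$ and $ny$ lie in $\wt Y_e$. They have the same image in the embedded complex $Y'_e$, so $ny\in P'_ey$. Since $G_v$ acts freely, $n\in P'_e$. This proves (4).
\end{proof}

\subsection{The conclusion of the proof}\label{sec:end}
Let $X$ be the total space and $G=\pi_1X$, and let $T$ be the Bass--Serre tree. Thus $\wt X$ is a tree of spaces over $T$. We call an edge of $\wt X$ \emph{horizontal} if it lies in a vertex space, and \emph{vertical} otherwise.

Let $M$ be the normal closure in $G$ of the subgroups $N_v$. By Proposition~\ref{prop:match}(1), $\ol G=G/M$ is the fundamental group of a graph of finite groups, with vertex groups $G_v/N_v$ and edge groups $P_e/N_e$. Its Bass--Serre tree is $\ol T=T/M$. The stabilizers in $M$ of vertices and edges of $T$ are the corresponding conjugates of the groups $N_v$ and $N_e$.

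Translating the data of Proposition~\ref{prop:match} by $G$, we attach a graph of colours to each vertex and edge of $T$. The groups $N_v$ and $N_e$ act trivially on colours, so this family descends to a $\ol G$-equivariant family of finite graphs $\Delta_t$ and $\Delta_f$ over $\ol T$. We enlarge it to provide colours for the vertical edges. Let $\Delta_f^+$ be obtained from $\Delta_f$ by adding a vertex $f$ adjacent to all of $\Delta_f$. Let $\Delta_t^+$ be obtained from $\Delta_t$ by adding, for each edge $f$ of $\ol T$ at $t$, a vertex $f$ adjacent exactly to the vertices of $\Delta_f$. By Proposition~\ref{prop:match}(2), $\Delta_f^+$ is an induced subgraph of $\Delta_t^+$.

Apply Lemma~\ref{lem:extension} to $\ol G$ and the graphs $\Delta_t^+$, $\Delta_f^+$. We obtain a finite graph $\Delta$, a finite-index subgroup $F\leq\ol G$, and embeddings $\iota_t$. Give a horizontal edge over $t$ the image under $\iota_t$ of its colour in $\Delta_t$. Give a vertical edge over $f$ the colour $\iota_t(f)$, where $t$ is either end of $f$. This assignment is invariant under the preimage of $F$ in $G$.

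\begin{claim}
This is a colouring of $\wt X$.
\end{claim}

Opposite sides of a square have the same colour, because the colourings $c_v$ restrict to the $c_e$ and the $\iota_t$ agree on the graphs $\Delta_f^+$. Each $\iota_t$ is an embedding onto an induced subgraph, so the condition at a vertex $x\in\wt X_v$ can be checked in the corresponding graph $\Delta_t^+$. There are three cases.

For two horizontal edges at $x$ the condition holds because $c_v$ is a colouring.

The vertical edges at $x$ correspond to pairs consisting of an end $\e$ of an edge $e$ at $v$ and a coset $gP_e\subseteq G_v$ with $x\in g\wt Y_e$. The colour of such an edge records $\e$ and $gN_vP_e$. By Proposition~\ref{prop:match}(4), distinct vertical edges at $x$ have distinct colours. They do not span a square, and their colours are not adjacent.

A horizontal edge at $x$ and the vertical edge corresponding to $g\wt Y_e$ have different colours. They span a square exactly when the horizontal edge lies in $g\wt Y_e$. By Proposition~\ref{prop:match}(2) and (3), this happens exactly when its colour lies in $g\Delta_e$, that is, when the two colours are adjacent. This proves the claim.

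\medskip

By Lemma~\ref{lem:criterion}, $X$ is virtually special. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
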